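\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Exponential approximation for boson sampling]{Exponential approximation and anticoncentration for boson sampling with linearly many modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Stein's method of exchangeable pairs, we find the limit law of the output probabilities of boson sampling with $n$ photons and $m=O(n)$ modes. We also prove that these probabilities anticoncentrate, with a bound independent of $n$. As a special case, the permanent of a Haar unitary matrix is shown to be asymptotically complex Gaussian, with an error term.
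\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine how the output probabilities of a random linear optical network are distributed when the number of modes is proportional to the number of photons. Let $m\ge n$ and let $U$ be Haar distributed on $U(m)$. An \emph{outcome} is a vector $S=(s_1,\dots,s_m)$ of nonnegative integers with sum $n$, and there are $d=\binom{m+n-1}{n}$ outcomes. Form the $n\times n$ matrix $U_S$ from the first $n$ columns of $U$ by taking $s_i$ copies of row $i$. In boson sampling \cite{AA}, the outcome $S$ has probability
\[ p_S(U)=\frac{|\Per(U_S)|^2}{s_1!\cdots s_m!}. \]

We study the mean one random variable $W=d\,p_S(U)$ in two cases. In the \emph{uniform case}, $S$ is uniform over all outcomes and independent of $U$. In the \emph{corner case}, $S=(1^n,0^{m-n})$, so that $U_S$ is the $n\times n$ corner of $U$. Throughout, $Z$ is exponential with mean one, $N$ is an independent standard normal, and $d_K$ is the Kolmogorov distance. Our two main results follow.

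\begin{theorem}\label{limit}
Suppose that $n\to\infty$ and $m/n\to\alpha\in[1,\infty)$. Then $W$ converges in distribution to $Ze^{\sigma N-\sigma^2/2}$, where
\[ e^{\sigma^2}=\frac{1+\alpha}{2}\ \text{ in the uniform case},\qquad e^{\sigma^2}=\frac{(1+\alpha)^2}{4\alpha}\ \text{ in the corner case}. \]
Moreover, with the first value of $\sigma$,
\begin{equation}\label{hist}
\sup_{x}\left|\frac{\#\{S:d\,p_S(U)\le x\}}{d}-\PP\big(Ze^{\sigma N-\sigma^2/2}\le x\big)\right|\to0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{theorem}\label{anti}
For each $\alpha\ge1$ there are $c,C>0$ such that in both cases, for all $n\le m\le\alpha n$ and all $\varepsilon>0$,
\[ \PP(W\le\varepsilon)\le C\varepsilon^{c}. \]
\end{theorem}

\noindent{\it Remark:} Statement \eqref{hist} describes the histogram of the output probabilities of a single typical network. It shows that the exponential (Porter--Thomas) law holds exactly when $\alpha=1$.

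\medskip

Anticoncentration is what links additive and multiplicative approximation of output probabilities in the hardness argument of Aaronson and Arkhipov \cite{AA}. They work with $m$ much larger than $n^2$, where $U_S$ is close to a Gaussian matrix. Their permanent anticoncentration conjecture for Gaussian matrices was recently proved by Koehler and Leung \cite{KL}. For comparison, we record the complex case of that result.

\begin{theorem}[\cite{KL}]\label{kl}
If $G$ is an $n\times n$ matrix of independent standard complex Gaussians, then $\PP(|\Per(G)|^2\le\varepsilon\,n!)\le Cn\varepsilon$ for all $\varepsilon>0$.
\end{theorem}

Experiments, however, operate with $m$ of order $n$. There the entries of $U_S$ are far from independent, a positive fraction of its rows are typically repeated, and Theorem \ref{kl} does not apply. The complexity theory of this regime was developed by Bouland et al.\ \cite{BBD}, where anticoncentration is supported numerically but left open. In the form used in \cite{AA}, it asks that for every $\delta>0$ one have $W\ge1/\mathrm{poly}(n,1/\delta)$ with probability $1-\delta$. The closest results we know are the second moment computations of \cite{KKZO} and \cite{MTM}. By the Paley--Zygmund inequality they show that $W$ is of order one with probability bounded below, but a second moment alone cannot rule out that $W$ is exponentially small half of the time. Theorem \ref{anti} gives the full statement, with no loss in $n$.

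The case $m=n$ is of separate interest. Rivin \cite[Section 8.4, Problem 1]{Ri} asked for a proof that the permanent of a Haar unitary matrix is asymptotically a circular complex Gaussian; see also the moment computations of Nezami \cite{Ne}. The law of $\Per(U)$ is invariant under rotations of $\C$, so the next theorem answers this question.

\begin{theorem}\label{haar}
If $U$ is Haar distributed on $U(n)$, then for an absolute constant $C$,
\[ d_K\left(\binom{2n-1}{n}|\Per(U)|^2,\,Z\right)\le Cn^{-1/4}. \]
\end{theorem}

We end the introduction with the sources of our methods. The starting point is the paper of Fulman and Ross \cite{FR}, who proved an exchangeable pairs bound for exponential approximation and applied it to $|\Tr(U)|^2$ by means of the heat kernel of $U(n)$. We use their bound and their pair, after conditioning on the span of the first $n$ columns of $U$. Their error terms can no longer be computed explicitly. We control them by the spectral argument behind the fourth moment theorems of Ledoux \cite{Le}, Azmoodeh, Campese and Poly \cite{ACP}, and Campese \cite{Ca}. For normal approximation of Laplace eigenfunctions by exchangeable pairs, see Meckes \cite{Me}. Decomposing second moments into irreducible representations is the approach of \cite{Ne}, \cite{KKZO}, \cite{MTM}, and exposing one row at a time was used for permanents by Tao and Vu \cite{TV}. The lognormal factor is identified by small subgraph conditioning \cite{RW}, \cite{Ja}, with second order freeness \cite{MSS} in place of cycle counts.

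\section{General theorem}\label{general}

This section gives an exponential approximation theorem for matrix coefficients of symmetric powers. Let $\HH_{k,r}$ be the $k$th symmetric power of $\C^r$. It is a unitary representation of $U(r)$ of dimension $d_{k,r}=\binom{k+r-1}{k}$, with the usual orthonormal basis of vectors $|s_1,\dots,s_r\rangle$, $\sum s_i=k$. We say that such a vector has $s_i$ photons in mode $i$. Inner products are linear in the second argument.

Let $\Delta$ be the Laplacian of $U(r)$ for the inner product $\Tr(\xi^*\xi')$ on its Lie algebra. The following facts are standard; see \cite{GW}.

\begin{lemma}\label{rep}
Let $r\ge2$.
\begin{enumerate}
\item $\HH_{k,r}\otimes\HH_{k,r}$ is the direct sum of the irreducible representations with highest weights $(k+j,k-j,0,\dots,0)$, $0\le j\le k$. Those with $j\equiv k \pmod 2$ make up the symmetric tensors. The $j$th has dimension
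\begin{equation}\label{dim}
(2j+1)\frac{(k+r-1+j)!\,(k+r-2-j)!}{(k+j+1)!\,(k-j)!\,(r-1)!\,(r-2)!}.
\end{equation}
\item The irreducible components of $\HH_{k,r}\otimes\overline{\HH_{k,r}}$ have highest weights $(i,0,\dots,0,-i)$, $0\le i\le k$.
\item On matrix coefficients of the representation with highest weight $(\lambda_i)$, the operator $-\Delta$ is the scalar $\sum_i\lambda_i(\lambda_i+r+1-2i)$.
\end{enumerate}
\end{lemma}

Let $\Pi_j$ be the projection onto the $j$th summand in part 1, and put
\[ \tau_j^{k,r}=\frac{\Tr\Pi_j}{d_{k,r}^2},\qquad w_j(\phi)=\|\Pi_j(\phi\otimes\phi)\|^2. \]
For a unit vector $\phi$, the numbers $w_j(\phi)$ form a probability distribution on the $j\equiv k$. All congruences below are modulo $2$.

\begin{theorem}\label{gen}
Let $k\ge1$, $r\ge2$, let $\phi,\psi\in\HH_{k,r}$ be unit vectors, and let $V$ be Haar distributed on $U(r)$. Set $\lambda=k(k+r-1)$ and
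\[ q_j=\frac{w_j(\phi)w_j(\psi)}{\tau_j^{k,r}},\qquad \kappa=\Big|\sum_jq_j-2\Big|+\sum_jq_j\frac{k+j(j+1)}{\lambda}. \]
Then $d_K\big(d_{k,r}|\langle\psi,V\phi\rangle|^2,Z\big)\le8\kappa^{1/4}$.
\end{theorem}

We deduce this from Theorem 1.1 of \cite{FR}, which reads as follows.

\begin{theorem}[\cite{FR}]\label{fr}
Let $(W,W')$ be exchangeable, with $W\ge0$ and $\E W^2<\infty$. Suppose that $\E[W'-W|\FF]=-a(W-1)+R$, where $a>0$ and $\FF\supseteq\sigma(W)$. Then for every $\delta>0$,
\begin{align*}
d_K(W,Z)\le{}&\frac8\delta\,\E\left|W-\frac{\E[(W'-W)^2|\FF]}{2a}\right|+\frac2\delta|\E W-1|\\
&+\left(\frac{5-6/e}{\delta}+\frac3{\delta^2}\right)\frac{\E|W'-W|^3}{a}+\frac8\delta\frac{\E|R|}{a}+\frac\delta2 .
\end{align*}
\end{theorem}

For the rest of this section only, let $F(V)=\sqrt{d_{k,r}}\langle\psi,V\phi\rangle$ and $W=|F|^2$. Then $\E W=1$ and $\Delta F=-\lambda F$. Define
\[ G=\frac{\nabla F\cdot\nabla\overline F}{\lambda},\qquad H=\frac{\nabla F\cdot\nabla F}{\lambda}, \]
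where the dot product is bilinear. The product rule gives
\begin{equation}\label{prod}
\Delta W=-2\lambda(W-G),\qquad |\nabla W|^2=2\lambda\big(WG+\mathrm{Re}(\overline F^2H)\big).
\end{equation}
The next lemma says that $G$ is near $1$ and $H$ is near $0$.

\begin{lemma}\label{GH}
We have $\E W^2\le2+\kappa$, $\E|H|^2\le\kappa$ and $\E(G-1)^2\le\kappa/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{rep} and Schur orthogonality, $F^2=\sum_jf_j$, where the $f_j$ are orthogonal, $\E|f_j|^2=q_j$, and $-\Delta f_j=(2\lambda-2k+2j(j+1))f_j$. Thus $\E W^2=\sum q_j$, and
\[ H=\Big(1+\frac{\Delta}{2\lambda}\Big)F^2=\sum_j\frac{k-j(j+1)}{\lambda}f_j. \]
Since $|k-j(j+1)|\le k^2\le\lambda$, the first two bounds follow.

By \eqref{prod}, $G-1=(1+\Delta/2\lambda)(W-1)$. By parts 2 and 3 of Lemma \ref{rep}, $W$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues $2i(i+r-1)\in[0,2\lambda]$. On these, $1+\Delta/2\lambda$ has eigenvalues in $[0,1]$. Hence
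\[ \E(G-1)^2\le\E[(W-1)(G-1)]=\E[WG]-1. \]
Substituting \eqref{prod} in $\E[W\Delta W]=-\E|\nabla W|^2$ gives
\[ 2\E[WG]=\E W^2-\E[\overline F^2H]=\sum_jq_j-\sum_jq_j\frac{k-j(j+1)}{\lambda}\le2+\kappa.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
We may assume $\kappa\le1$. As in \cite{FR}, obtain $V'$ from $V$ by running the heat kernel for time $t$, and let $W'=W(V')$. Reversibility makes $(W,W')$ exchangeable. For smooth $f$ we have $\E[f(V')|V]=f+t\Delta f+O(t^2)$, uniformly in $V$. With $a=2\lambda t$, \eqref{prod} therefore yields
\begin{align*}
\E[W'-W|V]&=-a(W-1)+a(G-1)+O(t^2),\\
\E[(W'-W)^2|V]&=2a\big(WG+\mathrm{Re}(\overline F^2H)\big)+O(t^2).
\end{align*}
The Laplacian of $(W(\cdot)-W(V))^4$ vanishes at $V$, so $\E(W'-W)^4=O(t^2)$ and $\E|W'-W|^3=O(t^{3/2})$.

Apply Theorem \ref{fr} and let $t\to0$. By the Cauchy--Schwarz inequality and Lemma \ref{GH},
\[ d_K(W,Z)\le\frac8\delta\,\E\big[(W+1)|G-1|+W|H|\big]+\frac\delta2\le\frac{32\sqrt\kappa}{\delta}+\frac\delta2. \]
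Take $\delta=8\kappa^{1/4}$.
\end{proof}

\section{Anticoncentration of $|\Per(U_S)|^2$}\label{secanti}

In this section we prove Theorem \ref{anti}. The columns of $U$ are revealed one at a time, which writes $W$ as a product of mean one factors. We show that each factor has a bounded negative moment whatever has happened before, and that second moments control how far the factors are from $1$.

Fix $\alpha$ and assume $2\le n\le m\le\alpha n$; for $n=1$, $W$ has the law of $m|U_{11}|^2$ and the theorem is clear. Positive constants $c,C$ depend only on $\alpha$ and may change from line to line.

Let $a_i$ be the annihilation operator of mode $i$, which lowers $s_i$ by one and multiplies by $\sqrt{s_i}$. Let $P_j$ be the Legendre polynomials, and define $K_l(i,j)$ by $x^lP_i(x)=\sum_jK_l(i,j)P_j(x)$. The recurrence
\begin{equation}\label{rec}
(2i+1)xP_i=(i+1)P_{i+1}+iP_{i-1}
\end{equation}
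shows that $K_l(i,\cdot)$ is a probability distribution on the $j\equiv i+l$. Our first lemma reduces second moments to computations with these polynomials.

\begin{lemma}\label{leg}
Let $r\ge2$.
\begin{enumerate}
\item $\sum_jw_j(|s_1,\dots,s_r\rangle)P_j(x)=\prod_iP_{s_i}(x)$.
\item If $\phi\in\HH_{k,r}$ is a unit vector and $\gamma$ is the matrix $(\langle a_i\phi,a_l\phi\rangle)$, then $\sum_jj(j+1)w_j(\phi)=k+\Tr\gamma^2$.
\item Let $\psi\in\HH_{k,r}$ be a random unit vector with $U(r)$-invariant law. Let $2\le r'\le r$, let $t\in\{0,1\}^{r-r'}$ have $l$ ones, and let $\psi'\in\HH_{k-l,r'}$ be the contraction of $\psi$ with $|t\rangle$ in the last $r-r'$ modes. Then
\[ \frac{d_{k,r}^2}{d_{k-l,r'}^2}\,\E w_i(\psi')=\tau_i^{k-l,r'}\sum_jK_l(i,j)\frac{\E w_j(\psi)}{\tau_j^{k,r}}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
On the tensor square of $\bigoplus_k\HH_{k,r}$, the operators $J=\sum_ia_i^*\otimes a_i$ and $J^*$ generate an action of $SU(2)$. By $(GL_r,GL_2)$ duality \cite{GW}, the range of $\Pi_j$ consists of vectors of spin $j$ and weight zero. So $J^*J=j(j+1)$ on this range, and the compression of $R_\theta=\exp(\theta(J-J^*)/2)$ to $\HH_{k,r}\otimes\HH_{k,r}$ is $\sum_jP_j(x)\Pi_j$, where $x=\cos\theta$. For a single mode, $|s\rangle\otimes|s\rangle$ has spin $s$ and weight zero. As $R_\theta$ is a tensor product over the modes, part 1 follows. Part 2 follows by expanding $\|J(\phi\otimes\phi)\|^2$ and using $a_ia_l^*=\delta_{il}+a_l^*a_i$.

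For part 3, Schur's lemma gives
\[ \E(\psi\psi^*)^{\otimes2}=d_{k,r}^{-2}\sum_j\frac{\E w_j(\psi)}{\tau_j^{k,r}}\Pi_j. \]
The quantity $\E w_i(\psi')$ is the trace of this operator against $B=\Pi_i'\otimes(|t\rangle\langle t|)^{\otimes2}$, where $\Pi'_i$ refers to $\HH_{k-l,r'}$. Since $\Tr(BR_\theta)=\Tr(\Pi_i')P_i(x)x^l$, we have $\Tr(B\Pi_j)=\Tr(\Pi_i')K_l(i,j)$.
\end{proof}

With $S$ as in either of our two cases, define
\[ \omega_j^k=w_j(|1^k\rangle),\qquad \nu_j=\E w_j(|S\rangle),\qquad \rho_j^k=\frac{\omega_j^k}{\tau_j^{k,k}},\qquad b_j=\frac{\nu_j}{\tau_j^{n,m}}. \]
Lemma \ref{weights} collects the estimates we need on these sequences.

\begin{lemma}\label{weights}
Let $2\le k\le r$ and $j\equiv k$.
\begin{enumerate}
\item $\omega_j^k\le C\frac{j+1}{k}e^{-cj^2/k}$ and $\tau_j^{k,r}\le C\omega_j^k$.
\item $|\rho_j^k-2|\le C\rho_j^k\,(1/k+j^4/k^3)$.
\item There is $p=p(\alpha)>1$ such that $\sum_j\omega_j^nb_j^p\le C$.
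\item If $n\to\infty$ and $m/n$ converges, then $\sum_j\tau_j^{n,n}b_j\to e^{\sigma^2}$, with $\sigma$ as in Theorem \ref{limit}.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k$ and $n$ are large. By part 1 of Lemma \ref{leg}, $\sum\omega_j^kP_j=x^k$. In the corner case $\nu=\omega^n$. In the uniform case, $d\sum\nu_jP_j$ is the coefficient of $z^n$ in $(1-2xz+z^2)^{-m/2}$, which is a Gegenbauer polynomial. The classical connection formulas \cite[\S18.18(iv)]{DLMF} give
\[ \omega_{j}^k=\frac{(2j+1)\,k!}{2^k\,l!\,(\frac32)_{k-l}}\quad(j=k-2l),\qquad
\nu_j=\frac{(2j+1)(\frac{m-1}2)_l(\frac m2)_{n-l}}{d\;l!\,(\frac32)_{n-l}}\quad(j=n-2l), \]
where $(a)_l$ is the rising factorial.

Define the \emph{slope} of a sequence $x_j$ at $j$ to be $\log\frac{x_j}{2j+1}-\log\frac{x_{j+2}}{2j+5}$. Put $y=j+3/2$ and
\[ \ell_a=\log\frac{a+y}{a-y}=2\sum_{q\text{ odd}}\frac{(y/a)^q}{q}. \]
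The formulas above and \eqref{dim} give the following slopes. The last column defines a number $B$.
\[
\begin{array}{l|l|l}
\text{sequence}&\text{slope}&B\\ \hline
\omega^k&\ell_{k+3/2}&2\\
2\tau^{k,r}&\ell_{k+1/2}+\ell_{k+3/2}-\ell_{k+r-3/2}-\ell_{k+r-1/2}&1+k/r\\
\nu\text{ (uniform case, }k=n)&\ell_{n+3/2}-\ell_{n+m-3/2}&2(1+n/m)
\end{array}
\]
Since $a\ell_a$ decreases in $a$ and is at least $2y$, each slope is at least $cy/k$. For $j=O(\sqrt k)$ it equals $(4+o(1))y/(Bk)$. The total masses on $j\equiv k$ are $1$, $1+1/d_{k,r}$ and $1$. Summing slopes, we find that each of the three sequences satisfies
\begin{equation}\label{ray}
x_j\le C\frac{j+1}ke^{-cj^2/k},\qquad x_j\sim\frac{2(2j+1)}{Bk}e^{-j^2/(Bk)}\ \text{ for }j=O(\sqrt k).
\end{equation}

Let $j_0\in\{0,1\}$ have the parity of $k$. The table shows that
\[ \log(\rho^k_{j+2}/\rho^k_j)=\ell_{k+1/2}-\ell_{2k-3/2}-\ell_{2k-1/2}. \]
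In the power series of the right side, the linear term is $O(y/k^2)$. The other terms are nonnegative, and their sum is $O(y^3/k^3)$ when $y\le k/2$. Hence $\rho_j^k\ge c\rho_{j_0}^k$ for all $j\equiv k$, and
\[ \rho_j^k=\rho_{j_0}^k\big(1+O(1/k+j^4/k^3)\big)\qquad\text{for }j\le k^{3/4}. \]
Multiplying by $\tau_j^{k,k}$, summing, and using \eqref{ray} gives $\rho_{j_0}^k=2+O(1/k)$. This proves part 2, because $|1-2/\rho_j^k|\le C$ for the remaining $j$. It also proves part 1 when $r=k$. By \eqref{dim}, $\tau_j^{k,r}/\tau_0^{k,r}$ is nonincreasing in $r$ and $\tau_0^{k,r}=\frac{r-1}{(k+1)(k+r-1)}$. So $\tau_j^{k,r}\le3\tau_j^{k,k}$, which completes part 1.

In both cases $b_{j_0}\le C$ and $\log(b_{j+2}/b_j)\le\ell_{n+1/2}-\ell_{n+m-1/2}$. Therefore
\[ \omega_j^nb_j^p\le C\frac{j+1}n\exp\Big((p-1)\sum\ell_{n+1/2}+\sum(\ell_{n+1/2}-\ell_{n+3/2})-\sum\ell_{n+m-1/2}\Big), \]
with sums over the indices $j_0,j_0+2,\dots,j-2$. The first sum is at most $Cj^2/n$. This is clear for $j\le n/2$, and the complete sum is at most $\sum\log\frac{2n+1}{n+1/2-y}\le Cn$. The terms of the second sum are at most $1/(n+1/2-y)$, so it is $O(1)$ for $j\le n/2$ and $O(\log n)$ otherwise. The third sum is at least $(j^2-2)/(2(n+m))$. Part 3 follows on taking $p$ close to $1$.

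By parts 1 and 3 and H\"older's inequality, the terms with $j\ge L\sqrt n$ in part 4 have a sum which tends to $0$ as $L\to\infty$, uniformly in $n$. Let $A=1+\lim n/m$, and let $B=2A$ in the uniform case and $B=2$ in the corner case. By \eqref{ray}, the limit in part 4 is
\[ \int_0^\infty\frac{A}{2B}e^{-x(1/B+1/2-1/A)}\,dx. \]
This equals $A/(2(A-1))$ and $A^2/(4(A-1))$ in the two cases, as claimed.
\end{proof}

The next lemma is the source of the bound for arbitrarily small $\varepsilon$. Like Lemma \ref{GH}, it comes from integration by parts on the unitary group. Note that it holds for every $\phi$.

\begin{lemma}\label{neg}
Let $\phi\in\HH_{k,r}$ be a unit vector, with $k\le r$, and let $V$ be Haar distributed on $U(r)$. Let $\phi_q$ be the component of $V\phi$ with $q$ photons in mode $r$, and let $X_q=\|\phi_q\|^2$.
\begin{enumerate}
\item If $r\ge3$, then $\E X_0^{-1/4}\le e^3$.
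\item If $k=r\ge2$, then $\E X_1^{-1/20}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<r$ put $E_i=a_r^*a_i$. Let $L_i$ and $L_i'$ denote differentiation along $V\mapsto e^{t\xi}V$, where $\xi$ acts as $E_i-E_i^*$ and as $\sqrt{-1}(E_i+E_i^*)$ respectively. Set
\[ \LL=\frac14\sum_{i<r}(L_i^2+L_i'^2),\qquad\Gamma(X)=\frac14\sum_{i<r}\big((L_iX)^2+(L_i'X)^2\big). \]
Invariance of Haar measure gives, for smooth real $X$ and $g$,
\begin{equation}\label{ibp}
\E\big[g'(X)\LL X+g''(X)\Gamma(X)\big]=0.
\end{equation}
Differentiating $X_q$ once and twice, we get
\begin{align}
\Gamma(X_q)&=\sum_{i<r}\big|\langle\phi_q,E_i\phi_{q-1}\rangle-\langle\phi_{q+1},E_i\phi_q\rangle\big|^2,\label{gam}\\
\LL X_q&=\sum_{i<r}\big(\|E_i\phi_{q-1}\|^2+\|E_i^*\phi_{q+1}\|^2-\|E_i\phi_q\|^2-\|E_i^*\phi_q\|^2\big).\notag
\end{align}
Also $\sum_i\|E_i\phi_q\|^2=(q+1)(k-q)X_q$ and $\sum_i\|E_i^*\phi_q\|^2=q(k-q+r-1)X_q$. With $T=kX_0+2(k+r-3)X_2$, these identities and the Cauchy--Schwarz inequality give
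\begin{align*}
\LL X_0&=(k+r-2)X_1-kX_0,&\Gamma(X_0)&\le kX_0X_1,\\
\LL X_1&=T-(3k+r-4)X_1,&\Gamma(X_1)&\le2X_1T.
\end{align*}

For part 1, let $k\ge1$ and $Y=X_0+\eta$ with $\eta>0$. Taking $g(x)=(x+\eta)^{-1/4}$ in \eqref{ibp} yields
\[ (r-2-k/4)\,\E\big[Y^{-5/4}X_1\big]\le k\,\E Y^{-1/4}. \]
Here $r-2-k/4\ge r/12$. So under the probability measure with density proportional to $Y^{-1/4}$, the variable $X_1/(kY)$ has mean at most $12/r$. Jensen's inequality for this measure gives
\[ \E(Y+X_1/k)^{-1/4}\ge(1+12/r)^{-1/4}\,\E Y^{-1/4}. \]
Using the subscript $0$ for the component with no photon in mode $r$, we have
\[ X_0+\frac{X_1}k=\frac1k\sum_{i=1}^r\|(a_iV\phi)_0\|^2=\frac1k\sum_{i=1}^r\|(Va_i\phi)_0\|^2, \]
because conjugation by $V$ transforms the $a_i$ by a unitary matrix. As $\sum\|a_i\phi\|^2=k$, the right side is a convex combination of variables $X_0$ belonging to unit vectors in $\HH_{k-1,r}$. Let $A_k$ be the supremum of $\E X_0^{-1/4}$ over unit vectors in $\HH_{k,r}$. Using convexity and letting $\eta\to0$, we obtain $A_k\le(1+12/r)^{1/4}A_{k-1}$. Since $A_0=1$, part 1 follows.

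For part 2, take $X=X_1$ and $g(x)=(x+\eta)^{3/4}$ in \eqref{ibp}. This gives
\[ \tfrac12\E\big[(X_1+\eta)^{-1/4}T\big]\le(3k+r-4)\,\E X_1^{3/4}\le4k. \]
Hence $\E[X_0X_1^{-1/4}]\le8$. If $r\ge3$, then part 1 and H\"older's inequality give
\[ \E X_1^{-1/20}\le\big(\E[X_0X_1^{-1/4}]\big)^{1/5}\big(\E X_0^{-1/4}\big)^{4/5}\le C. \]
If $k=r=2$, then $SU(2)$ acts on $\HH_{2,2}\cong\C^3$ through $SO(3)$. So $X_1=|\langle z,u\rangle|^2$, with $z\in\C^3$ a fixed unit vector and $u$ uniform on the unit sphere of $\mathbb{R}^3$, and the bound is immediate.
\end{proof}

We now introduce the martingale. Let $(t_1,\dots,t_m)=(1^n,0^{m-n})$, so that $p_S(U)=|\langle S|U|t_1,\dots,t_m\rangle|^2$. Put $\psi_m=U^{-1}|S\rangle$, and let $\psi_{r-1}$ be the contraction of $\psi_r$ with $|t_r\rangle$ in mode $r$. Thus $\psi_r\in\HH_{k,r}$, where from now on $k=\min(n,r)$. Let $\FF_r$ be generated by $S$ and columns $r+1,\dots,m$ of $U$.

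Replacing $U$ by $U(V^{-1}\oplus I)$, with $V\in U(r)$, leaves those columns unchanged and replaces $\psi_r$ by $V\psi_r$. So given $\FF_r$, the vector $\psi_r$ is uniform on an orbit of $U(r)$. By Lemma \ref{neg} it is almost surely nonzero. The variables
\[ M_r=\frac{d}{d_{k,r}}\|\psi_r\|^2,\qquad h_r=\Big(\sum_jw_j(\psi_r/\|\psi_r\|)\,(1+j^2/r)^2\Big)^{1/2} \]
are $\FF_r$-measurable, and $1\le h_r\le2r$ for $r\ge2$. The sequence $M_m=1,M_{m-1},\dots,M_1=W$ is a martingale. We write $Q=M_n$.

Lemma \ref{tail} shows that $h_r$ can be large only if $M_r$ is small.

\begin{lemma}\label{tail}
There are $c_0>0$ and $C_0\ge1$, depending only on $\alpha$, such that $\E[M_r^2e^{c_0h_r}]\le C_0$ for $2\le r\le m$.
\end{lemma}

\begin{proof}
Write $w_i=w_i(\psi_r/\|\psi_r\|)$. Part 3 of Lemma \ref{leg} gives
\begin{equation}\label{ann}
\E[M_r^2w_i]=\tau_i^{k,r}\sum_jK_{n-k}(i,j)b_j,
\end{equation}
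which vanishes unless $i\equiv k$. Since $x^{n-k}x^k=x^n$, we have $\sum_i\omega_i^kK_{n-k}(i,j)=\omega_j^n$. Let $p'$ be conjugate to the exponent $p$ of Lemma \ref{weights}. That lemma and H\"older's inequality give, for small $c_0$,
\[ \E\Big[M_r^2\sum_iw_ie^{c_0(1+i^2/r)}\Big]\le C\Big(\sum_i\omega_i^ke^{p'c_0i^2/k}\Big)^{1/p'}\Big(\sum_j\omega_j^nb_j^p\Big)^{1/p}\le C. \]
Any random variable $\zeta\ge0$ satisfies $\|\zeta\|_2\le\log\E e^\zeta+\sqrt2$, since it exceeds $\log\E e^\zeta+x$ with probability at most $e^{-x}$. Apply this to $c_0(1+i^2/r)$ under the distribution $(w_i)$.
\end{proof}

Next we bound a single step of the martingale in terms of $h_r$. The larger exponent for $r\le n$ is essential, since $\sum_{r\le n}1/r$ is unbounded.

\begin{lemma}\label{step}
For $0<s\le1/80$,
\[ \E\big[(M_{r-1}/M_r)^{-s}\,\big|\,\FF_r\big]\le\begin{cases}\exp(Csh_r/r),&n<r\le m,\\ \exp\big(C(h_r/r)^{3/2}\big),&2\le r\le n.\end{cases} \]
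\end{lemma}

\begin{proof}
Condition on $\FF_r$, write $\psi_r/\|\psi_r\|=V\phi$ with $V$ Haar distributed, and put $X=M_{r-1}/M_r$. In the notation of Lemma \ref{neg}, $X=X_q/\E X_q$ with $q=t_r$. Hence $\E X=1$ and $\E X^{-1/20}\le C$. By Jensen's inequality it is enough to treat $s=1/80$, and we may assume $r\ge10$. Taylor's formula on $[1/2,\infty)$ and H\"older's inequality give
\begin{equation}\label{taylor}
\E X^{-1/80}\le1+C\Var X+C\,\PP(X<1/2)^{3/4}.
\end{equation}
Summing part 3 of Lemma \ref{leg} over $i$, we get
\[ \E X^2=\sum_jw_j(\phi)\beta_j,\qquad\beta_j=\frac1{\tau_j^{k,r}}\sum_i\tau_i^{k-q,r-1}K_q(i,j). \]

Suppose first that $r>n$, so that $q=0$ and $k<r$. By \eqref{dim},
\[ \beta_j=\frac{(r-2)(k+r-1)^2}{(r-1)(k+r-1+j)(k+r-2-j)}=1+O\Big(\frac1r+\frac{j^2}{r^2}\Big). \]
So $\Var X\le Ch_r/r$. Further, $X=\frac{k+r-1}{r-1}X_0$ is a function of the last row of $V$, which is uniform on the unit sphere of $\C^r$, and it does not depend on the phase of that row. Its squared gradient on the sphere is therefore at most $16\Gamma(X_0)$. By \eqref{gam},
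\[ \Gamma(X_0)\le\sup_{|z|=1}\Big\|\sum_{i<r}z_ia_i\phi_0\Big\|^2\le\|\gamma\|, \]
and $\|\gamma\|^2\le2rh_r$ by part 2 of Lemma \ref{leg}. Concentration of measure on the sphere gives
\[ \PP(X<1/2)\le2e^{-cr/\|\gamma\|}\le C(\|\gamma\|/r)^4\le C(h_r/r)^2. \]
With \eqref{taylor}, this proves the first bound.

Now suppose that $r\le n$, so that $q=1$ and $k=r$. Put $\eta=1/r$ and $z=(j+\frac12)/r$. By \eqref{dim} and \eqref{rec},
\[ \beta_j=\frac{j\,g(\eta,z)+(j+1)\,g(\eta,-z)}{2j+1}, \]
where
\[ g(\eta,z)=\frac{4(2-\eta)^2(1-\eta)(1-2\eta)\big((1+z)^2-\eta^2/4\big)}{\big((2-\frac32\eta)^2-z^2\big)(2-\frac52\eta+z)(2-\frac72\eta+z)}. \]
The function $g$ is smooth for $0\le\eta\le1/10$ and $|z|\le21/20$. We have $g(\eta,0)=1+\eta/2+O(\eta^2)$ and
\[ g(0,z)=\frac{16(1+z)^2}{(2+z)^3(2-z)}=1+z+O(z^3). \]
Thus the even and odd parts of $g$ in $z$ satisfy
\[ g_{\rm ev}=1+\eta/2+O\big((\eta+z^2)^2\big),\qquad g_{\rm odd}=z\big(1+O(\eta+z^2)\big). \]
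It follows that $\beta_j=g_{\rm ev}-\frac{\eta}{2z}g_{\rm odd}=1+O((\eta+z^2)^2)$, and so $\Var X\le C(h_r/r)^2$. Chebyshev's inequality and \eqref{taylor} give the second bound.
\end{proof}

We can now assemble the steps.

\begin{proof}[Proof of Theorem \ref{anti}]
Let $\Xi_r=M_r^2e^{c_0h_r}$. We first show that for some $s=s(\alpha)\in(0,1/80]$,
\begin{equation}\label{Qneg}
\E Q^{-s}\le C_0.
\end{equation}
For $r>n$, the bound in Lemma \ref{step} can be written as $(\Xi_r/M_r^2)^\vartheta$, where $\vartheta=Ls/r$ and $L=L(\alpha)$. Let $s\le s_*=\min(1/80,1/(2L))$. H\"older's inequality and Lemma \ref{tail} give
\[ \E M_{r-1}^{-s}\le\E\big[M_r^{-s-2\vartheta}\Xi_r^\vartheta\big]\le\big(\E M_r^{-s'}\big)^{1-\vartheta}C_0^\vartheta\le\max\big(\E M_r^{-s'},C_0\big), \]
where $s'=(s+2\vartheta)/(1-\vartheta)\le se^{4L/r}$. Start from $s=s_*\alpha^{-4L}$ and apply this for $r=n+1,\dots,m$. Since $\sum_{n<r\le m}1/r\le\log\alpha$, the exponent never exceeds $s_*$. As $M_m=1$, we obtain \eqref{Qneg}.

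Keep this $s$. Let $t\ge1$ and $r_0=\min(n,\lceil At\rceil)$, where $A=A(\alpha)$ is large. Consider the four events
\begin{align*}
&Q^{-s}\le e^t,\\
&\Xi_r\le r^2e^t\quad\text{for all }2\le r\le n,\\
&(Q/M_r)^s\le\exp\Big(t+C\sum_{l=r+1}^n(h_l/l)^{3/2}\Big)\quad\text{for all }r\le n,\\
&(M_{r_0}/W)^s\le e^{t+Cr_0}.
\end{align*}
Each fails with probability at most $Ce^{-t}$. For the first two, use \eqref{Qneg}, Lemma \ref{tail} and Markov's inequality. For the third, use Lemma \ref{step} and the maximal inequality for nonnegative supermartingales. For the fourth, use Lemma \ref{step} and $h_r\le2r$.

Suppose that all four hold. We claim that $M_r^{-s}\le e^{3t}$ for $r_0\le r\le n$. This is true for $r=n$. Let $r_0\le r<n$ and assume it for all $l$ with $r<l\le n$. The second event then gives $h_l\le C(t+\log l)$ for these $l$, with $C$ independent of $A$. So the sum in the third event is at most $C(tA^{-1/2}+A^{-1/4})$. For large $A$ we get $(Q/M_r)^s\le e^{2t}$, and the claim follows by induction.

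The claim and the fourth event give $W\ge e^{-Ct}$. Thus $\PP(W<e^{-Ct})\le Ce^{-t}$ for all $t\ge1$, which is the theorem.
\end{proof}

\section{Exponential approximation of $|\Per(U_S)|^2$}

In this section we prove Theorems \ref{limit} and \ref{haar}. We write $W=Q\cdot(W/Q)$ and treat the two factors separately. To prove \eqref{hist} we need a second outcome. In the uniform case, let $S'$ be a copy of $S$ independent of $(S,U)$, and mark with a prime everything built from $(S',U)$. Statements about primed objects refer only to the uniform case.

Lemma \ref{cond} applies the general theorem to the second factor.

\begin{lemma}\label{cond}
Let $n\le m\le\alpha n$. There is an $\FF_n$-measurable $\kappa$ with $\E[Q^2\kappa]\le C/n$ and
\[ \sup_x\big|\PP(W/Q\le x\,|\,\FF_n)-\PP(Z\le x)\big|\le8\kappa^{1/4}. \]
As $n\to\infty$, the conditional law of $(W/Q,W'/Q')$ given $\FF_n$ and $S'$ converges weakly, in probability, to that of two independent copies of $Z$.
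\end{lemma}

\begin{proof}
Write $\psi_n/\|\psi_n\|=V\phi$, where $\phi$ is $\FF_n$-measurable and $V$ is an independent Haar element of $U(n)$. Then $W/Q=|F|^2$ with $F=\sqrt{d_{n,n}}\langle1^n|V\phi\rangle$. Apply Theorem \ref{gen} conditionally, with $q_j=\rho_j^nw_j(\phi)$. By part 2 of Lemma \ref{weights}, $\kappa\le C\KK(\phi\otimes\phi)$, where $\KK$ is the nonnegative quadratic form
\[ \KK(x)=\sum_{j\equiv n}\rho_j^n\Big(\frac1n+\frac{j^4}{n^3}\Big)\|\Pi_jx\|^2. \]
By \eqref{ann} with $r=n$, parts 1 and 3 of Lemma \ref{weights}, and H\"older's inequality,
\[ \E[Q^2\KK(\phi\otimes\phi)]=\sum_j\omega_j^nb_j\Big(\frac1n+\frac{j^4}{n^3}\Big)\le\frac Cn. \]
This proves the first assertion.

For the second, write $\psi_n'/\|\psi_n'\|=V\phi'$ with the same $V$. Since $\E|S\rangle\langle S|=I/d$, we have $\E[Q\phi\phi^*|U]=I/d_{n,n}$, and the same holds with primes. Independence of $S$ and $S'$ gives
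\[ \E[QQ'\KK(\phi\otimes\phi')]=\sum_j\omega_j^n\Big(\frac1n+\frac{j^4}{n^3}\Big)\le\frac Cn,\qquad\E\big[QQ'|\langle\phi,\phi'\rangle|^2\big]=\frac1{d_{n,n}}. \]
Fix $(z,z')\in\C^2$ of norm one and let $\chi=z\phi+z'\phi'$. By \eqref{Qneg}, $1/Q$ and $1/Q'$ are tight. So $\|\chi\|\to1$ and $\KK(\chi\otimes\chi)\to0$ in probability. Theorem \ref{gen} shows that the conditional law of $|zF+z'F'|^2$ tends to that of $Z$. The conditional law of $zF+z'F'$ is rotation invariant, so it tends to the standard complex Gaussian law. The Cram\'er--Wold device finishes the proof.
\end{proof}

To treat $Q$ we use known results on Haar unitary matrices. In the next lemma, part 1 is asymptotic freeness. The Gaussian limit and the covariances in part 2 are the second order freeness theorem of Mingo, \'Sniady and Speicher \cite{MSS}. The means tend to zero because an expected normalized trace differs from its free value by $O(m^{-2})$; see \cite{Co}.

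\begin{lemma}\label{free}
Let $H_0,D,D'$ be deterministic traceless Hermitian $m\times m$ matrices. Suppose that the normalized traces of all powers of $H_0$, and of all words in $D,D'$, converge as $m\to\infty$. Let $H$ be the conjugate of $H_0$ by a Haar unitary matrix.
\begin{enumerate}
\item For $a,l\ge0$, $m^{-1}\Tr\big(D^aH(DH)^l\big)\to0$ in probability.
\item The variables $\Tr((HD)^l)$ and $\Tr((HD')^l)$, $l\ge1$, converge jointly to centered Gaussians. For $D_1,D_2\in\{D,D'\}$, the limiting covariance of $\Tr((HD_1)^l)$ and $\Tr((HD_2)^{l'})$ is
\[ \delta_{ll'}\,l\,\lim\big(m^{-2}\Tr(H_0^2)\Tr(D_1D_2)\big)^l. \]
\end{enumerate}
\end{lemma}

Lemma \ref{logn} identifies the limit of $Q$.

\begin{lemma}\label{logn}
If $m/n\to\alpha$, then $Q$ converges in distribution to $e^{\sigma N-\sigma^2/2}$, and $(Q,Q')$ converges to two independent copies of this variable.
\end{lemma}

\begin{proof}
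We have $\E[Q|S]=1$. By \eqref{ann} and part 4 of Lemma \ref{weights}, $\E Q^2\to e^{\sigma^2}$. This settles the case $\alpha=1$, so assume $\mu=1/\alpha<1$.

Let $D=\mathrm{diag}(s_i-n/m)$. In the uniform case, $S$ is a vector of independent geometric variables of mean $n/m$ conditioned to have sum $n$, an event whose probability is of order $m^{-1/2}$. By a fourth moment bound, the mixed empirical moments of $(s_i,s_i')$ converge in probability to those of two independent geometric variables of mean $\mu$. In particular $m^{-1}\Tr(DD')\to0$ and $m^{-1}\Tr D^2\to\zeta$, where $\zeta=\mu(1+\mu)$. In the corner case the moments also converge, and $\zeta=\mu(1-\mu)$. By passing to subsequences, we may apply Lemma \ref{free} conditionally on the outcomes.

Let $A$ be the projection onto the span of the first $n$ columns of $U$. Then $Q=(d/d_{n,n})\langle S|A^{\otimes n}|S\rangle$. By Schur's lemma, $Q$ is the average, over unit vectors $v$ in the range of $A$, of
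\[ f_S(v)=d\,|\langle S|v^{\otimes n}\rangle|^2=\frac{d\,n!}{\prod_is_i!}\prod_i|v_i|^{2s_i}. \]
This is a probability density on the unit sphere of $\C^m$. So under the measure $\widetilde\PP=Q\cdot\PP$, the outcome $S$ has the same law as under $\PP$, and $A$ can be sampled as follows. Draw $v$ with density $f_S$, and let the range of $A$ be a uniform $n$-dimensional subspace containing $v$. Explicitly, let $A_0$ be an independent uniform projection of rank $n-1$, and set
\[ A=A_0+uu^*,\qquad u=\frac{(I-A_0)v}{\|(I-A_0)v\|}. \]
The same recipe with $v$ uniform produces the law of $A$ under $\PP$.

Put $H=A_0-\frac{n-1}mI$ and
\[ Y_l=\Tr\Big(\big((A-\tfrac{n-1}mI)D\big)^l\Big)=\Tr\big(((H+uu^*)D)^l\big). \]
Under $\widetilde\PP$ we can write $v=g/\|g\|$, where given $S$ the $g_i$ are independent and rotation invariant, and $|g_i|^2$ is Gamma with shape $1+s_i$. Let $\Sigma=\mathrm{diag}(1+s_i)$. For a fixed word $B$ in $H$ and $D$, the conditional mean of $g^*Bg$ is $\Tr(B\Sigma)$. Its conditional variance is at most $\Tr(B\Sigma B^*\Sigma)$, which is $O(m)$ by H\"older's inequality for traces. Hence, in probability,
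\[ v^*Bv=\frac1m\Tr B+\frac{\Tr(BD)}{(1+\mu)m}+o(1). \]
Under $\PP$ the same holds without the second term.

By part 1 of Lemma \ref{free}, $v^*Bv\to0$ under both measures for every alternating word $B$ which contains $H$. Since $I-A_0=(1-\frac{n-1}m)I-H$, we deduce that $u^*D(HD)^au\to0$ for $a\ge1$, and that $u^*Du=(1-\mu)v^*Dv+o(1)$. In the expansion of $Y_l$, each term containing $uu^*$ is a product of such scalars. Therefore, in probability,
\[ Y_l-\Tr((HD)^l)\to\begin{cases}0&\text{under }\PP,\\ \big((1-\mu)\zeta/(1+\mu)\big)^l&\text{under }\widetilde\PP.\end{cases} \]

Divide $Y_l$ by $\sqrt{l}\,(\mu(1-\mu)\zeta)^{l/2}$. By part 2 of Lemma \ref{free}, the normalized variables converge under $\PP$ to independent standard normals $N_l$. Under $\widetilde\PP$ they converge to independent normals with variance one and means
\[ \sqrt{\theta^l/l},\qquad\text{where }\theta=\frac{(1-\mu)\zeta}{\mu(1+\mu)^2}. \]
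Thus $\theta=\frac{\alpha-1}{\alpha+1}$ in the uniform case and $\theta=(\frac{\alpha-1}{\alpha+1})^2$ in the corner case. In both, $\sum_l\theta^l/l=-\log(1-\theta)=\sigma^2$.

Let $(Q_\infty,N_1,N_2,\dots)$ be a subsequential joint limit under $\PP$. Since $Q$ is bounded in $L^2$, the two limits just found imply
\[ \E[Q_\infty|N_1,\dots,N_L]=\Lambda_L:=\exp\sum_{l\le L}\Big(\sqrt{\theta^l/l}\,N_l-\frac{\theta^l}{2l}\Big). \]
By Fatou's lemma, $\E(Q_\infty-\Lambda_L)^2\le e^{\sigma^2}-\E\Lambda_L^2$, which tends to $0$ as $L\to\infty$. So $Q_\infty=\lim\Lambda_L$, which has the stated law. The same argument expresses the limit of $Q'$ through normals $N_l'$. These are independent of the $N_l$ by Lemma \ref{free}, since $m^{-1}\Tr(DD')\to0$.
\end{proof}

The remaining theorems now follow quickly.

\begin{proof}[Proof of Theorem \ref{limit}]
By Lemma \ref{cond} and \eqref{Qneg}, $\kappa\to0$ in probability. So $W/Q$ converges to $Z$ and is asymptotically independent of $Q$. Lemma \ref{logn} gives the first assertion.

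In the uniform case, the two lemmas show that $(W,W')$ converges to two independent copies of the limit. The proportion in \eqref{hist} has mean $\PP(W\le x)$ and second moment $\PP(W\le x,W'\le x)$. It therefore converges in probability for each $x$. The limiting distribution function is continuous, so the convergence is uniform in $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{haar}]
We may assume $n\ge2$. Take the corner case with $m=n$, in which $Q=1$. Lemma \ref{cond} gives $d_K(W,Z)\le8(\E\kappa)^{1/4}\le Cn^{-1/4}$.
\end{proof}

{\it Remarks:}
\begin{enumerate}
\item Since $\E W^2=\sum_j\omega_j^nb_j$ is bounded, \eqref{hist} extends to continuous test functions of subquadratic growth. For example, the Shannon entropy of the output distribution is, in probability,
\[ \log d-1+\gamma_{\rm E}-\tfrac12\log\tfrac{1+\alpha}2+o(1), \]
where $\gamma_{\rm E}$ is Euler's constant. Its total variation distance from the uniform distribution tends to $\frac12\E|Ze^{\sigma N-\sigma^2/2}-1|$, which is $1/e$ when $\alpha=1$.

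\item The exponent $c$ produced by our proof of Theorem \ref{anti} is small, while the limit law suggests $c=1$. It also tends to $0$ as $\alpha\to\infty$. We therefore do not obtain a polynomial anticoncentration bound in the range $n\ll m\ll n^2$.
\end{enumerate}

\end{document}
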